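\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\OS{{\mathcal O}_S}
\def\SL{{\mathbf{SL}}}
\def\se{\subseteq}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}

\title[The rank theorem for polynomial rings]{The rank theorem for special linear groups over arithmetic polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\OS$ be a ring of $S$-integers in a number field. We prove that $\SL_n(\OS[t])$ is of type $F_{n-2}$ and not of type $FP_{n-1}$. In particular, the bound of Bux-Mohammadi-Wortman for $\SL_n(\ZZ[t])$ is sharp for every $n$, and $\SL_4(\ZZ[t])$ is finitely presented.

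The proof has two main ingredients. One is a version of Schulz's theorem on hemisphere complexes that holds over every commutative ring. The other extends Suslin's stability theorem for Volodin $K$-theory by one degree for the rings $\OS[t]$.
\end{abstract}

\maketitle

The purpose of this paper is to prove Theorem~\ref{t:main}. We begin with the results on which it is modeled.

\subsection{The rank theorem for arithmetic groups}
A group is of type $F_m$ if it has a classifying space with finite $m$-skeleton. It is of type $FP_m$ if its trivial module has a projective resolution that is finitely generated through degree $m$. For $m\geq2$, type $F_m$ is equivalent to type $FP_m$ together with finite presentability.

Let $\OS$ be a ring of $S$-integers in a global field $K$. Let $\bf G$ be an isotropic, absolutely almost simple $K$-group, and let $k$ be the sum of its local ranks at the places of $S$. If $K$ is a number field then ${\bf G}(\OS)$ is of type $F_m$ for all $m$ \cite{BS}. For function fields, Bux-K\"ohl-Witzel \cite{BKW} proved the positive half, and Bux-Wortman \cite{BW1} the negative half, of

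\begin{theorem}\label{t:rank}
If $K$ is a function field, then ${\bf G}(\OS)$ is of type $F_{k-1}$ and not of type $FP_k$. In particular, $\SL_n(\mathbb F_q[t])$ is of type $F_{n-2}$ and not of type $FP_{n-1}$.
\end{theorem}

Following \cite{BW1}, Bestvina-Eskin-Wortman \cite{BEW} treat the positive half as a consequence of a principle that does not depend on the characteristic: a filling of dimension less than the rank can be moved from the ambient space into the group. They prove this with polynomial control of volume in dimensions less than $|S|$. Leuzinger-Young \cite{LY} prove the sharp filling inequalities for lattices in real semisimple groups. See \cite{SW} for recent work on the $S$-arithmetic case.

\subsection{Polynomials with integer coefficients}
The basic test of this principle beyond lattices is $\SL_n(\ZZ[t])$. Like $\SL_n(\mathbb F_q[t])$, it acts on a Euclidean building of dimension $n-1$, the one given by the degree valuation. But that building is not locally finite, and the reduction theory behind Theorem~\ref{t:rank} does not apply to the action. Bux-Mohammadi-Wortman \cite{BMW} showed that the negative half of the rank theorem persists:

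\begin{theorem}\label{t:bmw}
$\SL_n(\ZZ[t])$ is not of type $FP_{n-1}$.
\end{theorem}

The case $n=2$ goes back to Nagao \cite{N}, and Krsti\'c-McCool had shown that $\SL_3(\ZZ[t])$ is not finitely presented \cite{KM}.

The known positive results are in dimensions $1$ and $2$. Suslin proved that $\SL_n(\ZZ[t])$ is finitely generated for $n\geq3$ \cite{Su1}. It is finitely presented for $n\geq5$, by finite presentability of Steinberg groups \cite{RS,KM} and stability for $K_2$. We know of no earlier result in the literature that decides finite presentability for $n=4$, or that gives type $F_3$ for any $n$.

\subsection{Main result}
We prove the full rank theorem for these groups.

\begin{theorem}\label{t:main}
Let $\OS$ be a ring of $S$-integers in a number field, and let $n\geq2$. Then $\SL_n(\OS[t])$ is of type $F_{n-2}$ and not of type $FP_{n-1}$.
\end{theorem}

Notice that the answer depends on neither $K$ nor $S$. The new part is the positive half. In its lowest new case the proof gives

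\begin{corollary}\label{c:four}
$\SL_4(\ZZ[t])$ is finitely presented. It is the quotient of the Steinberg group ${\rm St}_4(\ZZ[t])$ by the single relation $$(x_{12}(1)x_{21}(-1)x_{12}(1))^4=1$$
\end{corollary}

We do not estimate the volumes of our fillings, and we do not treat other Chevalley groups or more variables.

\subsection{Hemispheres over a ring}
The local input to Theorem~\ref{t:rank} is Schulz's theorem that open hemispheres in thick spherical buildings are highly connected \cite{Sch}. We need a substitute that involves only flags defined by unitriangular matrices over a ring.

Let $D$ be a nonzero commutative ring. Divide $I=\{1,\ldots,n\}$ into $b$ consecutive blocks, and let $U\leq\SL_n(D)$ be the corresponding group of block upper unitriangular matrices. For $A\se I$, let $D^A$ be the coordinate submodule of $D^I$. For a function $\chi$ on $I$, put $\chi(A)=\sum_{i\in A}\chi(i)$.

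\begin{theorem}\label{t:hemi}
Suppose $\chi:I\to\RR$ is nonzero, nonincreasing, and constant on blocks, and that $\chi(I)=0$. Then the poset $$\{\,uD^A\mid u\in U,\ \chi(A)<0\,\}$$ has trivial reduced homology in degrees at most $b-3$.
\end{theorem}

\subsection{Outline of proof}
Section~\ref{s:pre} fixes notation, and Section~\ref{s:ex} describes the two smallest cases.

In Section~\ref{s:z} we replace the building by a complex $Z$ that projects to a single apartment and has nilpotent cell stabilizers. The construction is suggested by Soul\'e's fundamental domain \cite{So}. The complex $Z$ is not contractible, but it has the homology of Volodin's space, and that homology is finitely generated through degree $n-3$. This rests on Proposition~\ref{p:stab}, whose proof is deferred to the appendix, Section~\ref{s:app}.

Section~\ref{s:hemi} proves Theorem~\ref{t:hemi}. Section~\ref{s:push} uses it to move every filling of dimension at most $n-2$ into a cocompact part of $Z$ (Proposition~\ref{p:push}). These two sections are valid over any commutative ring of coefficients.

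Theorem~\ref{t:main} is deduced in Section~\ref{s:proof}. That section needs only Section~\ref{s:z} and the statement of Proposition~\ref{p:push}.

\section{Preliminaries}\label{s:pre}

Homology has integer coefficients. A complex is \emph{$k$-acyclic} if its reduced homology vanishes in degrees at most $k$. The empty complex has reduced homology in degree $-1$. If the reduced homology of two complexes vanishes below degrees $p$ and $q$ respectively, then that of their join vanishes below degree $p+q+1$.

We write $[n]=\{1,\ldots,n\}$, and we denote elementary matrices by $x_{ij}(r)$.

\subsection{Adding vertices}\label{ss:add}
Suppose $L'$ is obtained from a simplicial complex $L$ by adding pairwise nonadjacent vertices. Then $H_j(L',L)$ is the sum of the groups $\widetilde H_{j-1}$ of their links. We use two consequences.
\begin{quote}
$(i)$ If $L$ is $k$-acyclic and the links are $(k-1)$-acyclic, then $L'$ is $k$-acyclic.

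\medskip\noindent
$(ii)$ If $L'$ is $k$-acyclic, and each link is either $k$-acyclic or null-homotopic in $L$, then $L$ is $k$-acyclic.
\end{quote}

\subsection{Flags}\label{ss:flags}
Let $\pi$ be an ordered partition of a finite set $I$. We call its parts \emph{blocks}. Let $U_\pi(D)$ be the group of $I\times I$ matrices over $D$ that agree with the identity except at positions $(i,j)$ where the block of $i$ precedes the block of $j$. A linear order is regarded as an ordered partition into singletons.

A submodule of $D^I$ has \emph{type} $A$ if it equals $uD^A$ for some $u\in U_\pi(D)$. Equivalently, it is spanned by vectors $w_i$, $i\in A$, such that $w_i-e_i$ is supported on the blocks before the block of $i$. Any such vectors in a submodule of type $A$ form a basis of it, and the type is determined by the submodule. Hence every chain of such submodules is a $U_\pi(D)$-translate of a chain of coordinate submodules.

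Let $\Delta_I$ be the complex of chains of submodules of nonempty proper type. Subsets of $I$ inherit ordered partitions. The link of $D^A$ in $\Delta_I$ is $\Delta_A*\Delta_{I-A}$, where a vertex $W$ of the second factor stands for $D^A\oplus W$.

\subsection{Volodin's space}\label{ss:vol}
For a commutative ring $R$, let $V_I$ be the following simplicial set. Its $p$-simplices are the tuples $(g_0,\ldots,g_p)$ in $\SL_I(R)$ such that, for some linear order $\pi$, all $g_i^{-1}g_j$ lie in $U_\pi(R)$. Put $V_n=V_{[n]}$ and $V_\infty=\bigcup_nV_n$.

Suppose $R=\OS[t]$ and $n\geq3$. Then $\SL_n(R)$ is generated by elementary matrices \cite{BMS,Su1}, so $V_n$ is connected. Its fundamental group is the kernel $K_2(n,R)$ of ${\rm St}_n(R)\to\SL_n(R)$. The space $V_\infty$ is homotopy equivalent to a loop space, and $\pi_j(V_\infty)=K_{j+1}(R)$ for $j\geq1$. See \cite{Su2}.

Quillen proved that $K_j(\OS[t])=K_j(\OS)$ and that these groups are finitely generated \cite{Q1,Q2}. Therefore every $H_j(V_\infty)$ is finitely generated.

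\section{Two examples to keep in mind}\label{s:ex}

Let $D=\ZZ$. Nothing in this section is used in the proofs.

\subsection{Generators for $n=3$}
Consider the upper unitriangular matrices with $\deg g_{ij}\leq y_i-y_j$, where $y=(N,0,-N)$ and $N$ is large. Taking the coefficient of $t^{y_i-y_j}$ in each entry maps this group onto the integral Heisenberg group.

We can move $y$ toward the origin by raising its last coordinate, or its last two coordinates. The matrices that remain allowed have leading coefficients in $x_{12}(\ZZ)$ in the first case and in $x_{23}(\ZZ)$ in the second. For $\chi=(1,0,-1)$, the poset in Theorem~\ref{t:hemi} is the coset graph of these two subgroups. It is connected because they generate the Heisenberg group. This is the identity $x_{13}(t^{2N})=[x_{12}(t^N),x_{23}(t^N)]$.

\subsection{Relations for $n=4$}
Take $\chi=(1,1,-1,-1)$ and four blocks. No $D^A$ with $\chi(A)<0$ is preserved by both $x_{13}(1)$ and $x_{24}(1)$. So the relation $[x_{13}(t^N),x_{24}(t^N)]=1$ cannot be moved toward the origin as it stands, and it has to be derived from other relations.

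The submodules responsible for this are those with $\chi(A)=0$, such as $D^{\{1,3\}}$. They form the equator of the hemisphere, and most of Section~\ref{s:hemi} is spent removing them.

\section{A complex that projects to an apartment}\label{s:z}

Let $R=D[t]$ and $\Gamma=\SL_n(R)$.

\subsection{The complex $Z$}
Let $E=\RR^n/\RR(1,\ldots,1)$, identified with the hyperplane of vectors of sum zero. The hyperplanes $y_i-y_j\in\ZZ$ triangulate $E$, and the vertices are the images of the points of $\ZZ^n$.

Let $\Pi$ be the permutohedron. Its faces correspond to the ordered partitions $\pi$ of $[n]$. A partition with $b$ blocks is a face of dimension $n-b$, and its own faces are its refinements.

For a simplex $\sigma$ of $E$, let
$$\Gamma_{\sigma,\pi}=\{\,g\in\Gamma\mid g(0)\in U_\pi(D)\text{ and }\deg g_{ij}\leq y_i-y_j\text{ for all }y\in\sigma\,\}$$
where $\deg0=-\infty$. Fix a point $y$ in the interior of $\sigma$. Order $[n]$ by decreasing $y_i$, and break ties as far as possible using $\pi$. This gives an ordered partition $\pi_y$, each of whose blocks lies in a block of $\pi$. The set $\Gamma_{\sigma,\pi}$ is a subgroup of $U_{\pi_y}(R)$.

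These groups grow on passing to faces. We let $Z$ be the quotient of $\Gamma\times E\times\Pi$ in which $(g,p)$ and $(g',p)$ are identified if $p$ lies in the open cell $\sigma\times\pi$ and $g^{-1}g'\in\Gamma_{\sigma,\pi}$.

For a fixed $\pi$, the same construction over $E$ gives a simplicial complex $Z_\pi$. The cells of $Z$ are the products $\tau\times\pi$ with $\tau$ a simplex of $Z_\pi$. The \emph{position} of such a cell is the barycenter of the image of $\tau$ in $E$.

Let $Z(r)$ be the smallest subcomplex that contains all cells whose positions have norm at most $r$. It has finitely many $\Gamma$-orbits of cells.

\subsection{Homology of $Z$}

\begin{lemma}\label{l:zv}
$H_*(Z)\cong H_*(V_n)$.
\end{lemma}

\begin{proof}
Form the double complex spanned by the pairs consisting of a cell $\sigma\times\pi$ and a tuple $(g_0,\ldots,g_p)$ in a single left coset of $\Gamma_{\sigma,\pi}$. For a fixed cell the tuples resolve $\ZZ[\Gamma/\Gamma_{\sigma,\pi}]$. So the total homology is $H_*(Z)$.

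For a fixed tuple the cells form a product subcomplex of $E\times\Pi$, which is nonempty exactly when the tuple is a simplex of $V_n$. Its first factor is convex. Its second factor consists of the $\pi$ in which $i$ precedes $j$ for certain pairs $(i,j)$. These faces are dual to the cones of the braid arrangement that make up an open convex set, so their union is contractible. Hence the total homology is also $H_*(V_n)$.
\end{proof}

In the appendix we prove

\begin{proposition}\label{p:stab}
If $R=\OS[t]$, then $H_q(V_N,V_{N-1})=0$ for $q\leq N-3$.
\end{proposition}

It follows that $H_j(V_n)=H_j(V_\infty)$ for $j\leq n-3$. With Section~\ref{ss:vol} this gives

\begin{corollary}\label{c:fg}
If $D=\OS$ and $n\geq3$, then $Z$ is connected and $H_j(Z)$ is a finitely generated abelian group for $j\leq n-3$.
\end{corollary}

\subsection{Links}
The vertices of an $e$-simplex $\sigma$ of $E$ have representatives $y^0,\ldots,y^e\in\ZZ^n$ with $y^{j+1}=y^j+{\bf1}_{C_j}$. Here $y^{e+1}=y^0+{\bf1}_{[n]}$, and $C_0,\ldots,C_e$ is a partition of $[n]$. We call the $C_j$ the \emph{classes} of $\sigma$, or of any simplex lying over $\sigma$. They are cyclically ordered, and deleting a vertex merges the two classes on either side of it.

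Give each class the ordered partition induced by $\pi_y$. In total, the classes have at least as many blocks as $\pi$.

\begin{lemma}\label{l:link}
The link in $Z_\pi$ of a simplex over $\sigma$ is $\Delta_{C_0}*\cdots*\Delta_{C_e}$. A vertex of type $A$ in $\Delta_{C_j}$ lies over $y^j+{\bf1}_A$.
\end{lemma}

\begin{proof}
The link of $\sigma$ in $E$ is the join of the complexes of chains of nonempty proper subsets $A\subset C_j$, with $A$ corresponding to $y^j+{\bf1}_A$.

For $g\in\Gamma_{\sigma,\pi}$, let $\ell_j(g)$ be the $C_j\times C_j$ matrix whose $(i,k)$ entry is the coefficient of $t^{y_i-y_k}$ in $g_{ik}$. The number $y_i-y_k$ is an integer exactly when $i$ and $k$ lie in the same class. Hence $(\ell_0,\ldots,\ell_e)$ is a homomorphism onto the product of the block unitriangular groups of the classes. An element $g$ satisfies the degree conditions at $y^j+{\bf1}_A$ if and only if $\ell_j(g)$ preserves $D^A$. The lemma follows.
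\end{proof}

\section{Filling cycles in hemispheres}\label{s:hemi}

This section proves Theorem~\ref{t:hemi}. We fix $I$ and its $b$ blocks, which are intervals, and we write $U$ for the block unitriangular group.

\subsection{Closed hemispheres}
A closed hemisphere is highly connected with no hypothesis on its pole, and the blocks cost nothing.

\begin{lemma}\label{l:closed}
Let $\psi:I\to\RR$ satisfy $\psi(I)=0$. The full subcomplex of $\Delta_I$ on the vertices whose types satisfy $\psi(A)\leq0$ is $(|I|-3)$-acyclic.
\end{lemma}

\begin{proof}
Let $P$ be a strict partial order on $I$ that is contained in the order given by the blocks. Let $U_P\leq U$ consist of the matrices whose off-diagonal entries are supported on $P$. For a tuple $\omega=(u_0,\ldots,u_p)$ in $U$, let $P(\omega)$ be the smallest $P$ with all $u_i^{-1}u_j\in U_P$.

As in Lemma~\ref{l:zv}, the reduced homology in question is computed by a double complex. It is spanned by the pairs consisting of a tuple $\omega$ and a possibly empty chain of nonempty proper sets $A$ that satisfy $\psi(A)\leq0$ and are closed downward under $P(\omega)$. Filter it by the cardinality of $P(\omega)$. The graded pieces are the complexes $M_P\otimes\widetilde C_*(L_P)$, where $M_P$ is spanned by the tuples with $P(\omega)=P$, and $L_P$ is the complex of chains of sets just described.

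Let $P$ have $j$ covering relations. The entries at these relations define a surjective homomorphism $U_P\to D^j$. Every smaller order omits a covering relation. So $M_P$ is a sum of copies of the complex of all tuples in $U_P$, modulo the tuples on which one of these $j$ entries is constant. The tuples on which $i$ specified entries are constant resolve $\ZZ[D^i]$. By Mayer-Vietoris, each copy has the homology of the $j$-th tensor power of the complex $\ZZ[D]\to\ZZ$, placed in degrees $1$ and $0$. This homology lies in degree $j$.

The vectors ${\bf1}_A$, with $A$ closed downward, triangulate the cone in $\RR^I/\RR{\bf1}_I$ defined by $v_i\geq v_k$ for the covering relations $(i,k)$. Thus $L_P$ is a deformation retract of the set of rays in that cone on which $\langle\psi,v\rangle\leq0$. This set is contractible unless the $j+1$ inequalities define a linear subspace. In that case the $j+1$ functionals are linearly dependent, and the set is a sphere of dimension at least $|I|-2-j$.

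So no graded piece has homology below degree $|I|-2$.
\end{proof}

\subsection{Contracting a link toward a complement}
As in \cite{Sch}, we will remove a vertex by contracting its link toward an opposite vertex.

Let $L_1\se\Delta_A$ and $L_2\se\Delta_{I-A}$ be full subcomplexes. Let $\Sigma$ be the poset of the submodules $W_1\oplus W_2$, other than $0$, $D^A$ and $D^I$, with
$$W_1\in L_1\cup\{0,D^A\}\qquad\text{and}\qquad W_2\in L_2\cup\{0,D^{I-A}\}$$
It contains the subcomplex $L_1*L_2$ of the link of $D^A$.

\begin{lemma}\label{l:sigma}
$\Sigma$ is contractible.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the subposet where $W_2\neq0$. It is contracted by $W_1\oplus W_2\supseteq W_2\se D^{I-A}$. Each remaining element is some $W\in L_1$. The part of $\Sigma'$ above $W$ is contracted by $W_1\oplus W_2\supseteq W\oplus W_2\se W\oplus D^{I-A}$. By Quillen's fiber lemma, $\Sigma'\to\Sigma$ is a homotopy equivalence.
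\end{proof}

\subsection{Removing the equator}
Let $\chi$ be nonincreasing and constant on blocks, with $\chi(I)=0$. For $J\se I$, let $\Delta_I[J]$ be the full subcomplex of $\Delta_I$ on the vertices whose type $A$ satisfies
$$\chi(A)<0,\qquad\text{or}\qquad\chi(A)=0\text{ and }A\cap J\in\{\emptyset,J\}$$
Call $J$ \emph{admissible} if $|J|=1$ or if $\chi$ is not constant on $J$. Theorem~\ref{t:hemi} is the case $J=I$ of

\begin{proposition}\label{p:equator}
If $J$ is an admissible interval in $I$, then $\Delta_I[J]$ is $(b-3)$-acyclic.
\end{proposition}

\begin{proof}
Put $k=b-3$ and $\Delta=\Delta_I$. We induct on $|I|$ and then on $|J|$. The case $|J|=1$ is Lemma~\ref{l:closed}.

Let $|J|\geq2$. One of the endpoints of $J$ can be removed leaving an admissible interval. Passing to annihilators reverses the order of $I$, replaces types by their complements, and replaces $\chi$ by $-\chi$. So we may assume that $J-\min J$ is admissible. By induction, $\Delta[J-\min J]$ is $k$-acyclic.

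\medskip\noindent\emph{Step 1: links.}
Let $a\in J$ be any element with $J-a$ admissible. The vertices of $\Delta[J-a]$ outside $\Delta[J]$ have $\chi(A)=0$, and they fall into two sets: $\cA^a$, where $A\cap J=\{a\}$, and $\cB^a$, where $A\cap J=J-a$. No vertex of the first set is adjacent to one of the second.

We will always add vertices of $\cA^a$ in order of decreasing $|A|$, and vertices of $\cB^a$ in order of increasing $|A|$. Consider the link of a vertex of type $A$ when it is added. Let $X$ be whichever of $A$ and $I-A$ contains $a$, and let $Y$ be the other.

The link is the join of $\Delta_Y[J-a]$ and a subcomplex of $\Delta_X$. The latter consists of the types $A'$ with $\chi(A')<0$, together with those types with $\chi(A')=0$ that omit $a$ (for $\cA^a$) or contain $a$ (for $\cB^a$). It is the complex of Lemma~\ref{l:closed} for $\psi=\chi\pm\epsilon({\bf1}_{\{a\}}-1/|X|)$, with $\epsilon$ small. So it is $(|X|-3)$-acyclic.

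The set $J-a$ is an admissible interval in $Y$. By induction $\Delta_Y[J-a]$ is $(b_Y-3)$-acyclic, where $b_Y$ is the number of blocks that meet $Y$. Thus the link is $(|X|+b_Y-4)$-acyclic. Now $|X|+b_Y\geq b$, with equality only if $X$ is a union of one-element blocks. We conclude:
\begin{quote}
$(*)$ The link is $(k-1)$-acyclic. It is $k$-acyclic unless $X$ is a union of one-element blocks.
\end{quote}

\medskip\noindent\emph{Step 2: the claim.}
Suppose that $a,a+1\in J$, that $J-a$ is admissible, and that $\Delta[J-a]$ is $k$-acyclic. We claim that either $\Delta[J]$ is $k$-acyclic, or else $\chi(a)=\chi(a+1)$ and $\Delta[J-(a+1)]$ is $k$-acyclic.

In the second case $J-(a+1)$ is admissible too. So we can apply the claim repeatedly, starting at $a=\min J$. Since $\chi$ is not constant on $J$, this proves the proposition.

If the block of $a$ has more than one element, then $\Delta[J]$ is $k$-acyclic by $(*)$ and \ref{ss:add}$(ii)$. Assume from now on that $\{a\}$ is a block.

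Then $u\mapsto u_{a,a+1}$ is a homomorphism $U\to D$. If $a+1\in A$ and $a\notin A$, it vanishes on the stabilizer of $D^A$, and we call $u_{a,a+1}$ the \emph{slope} of $uD^A$. Adjacent vertices that have slopes have the same slope.

Let $\cB_0$ be the set of vertices of slope $0$ in $\cB^a$. If $\chi(a)=\chi(a+1)$, let $\cA_1$ be the set of vertices of slope $1$ in $\cA^{a+1}$. Otherwise let $\cA_1=\emptyset$. Unions below denote full subcomplexes. Since vertices of different slopes are not adjacent, all the links that occur are those computed in Step~1.

\medskip\noindent\emph{Step 3: $\Delta[J]\cup\cB_0$ is $k$-acyclic.}
We pass from this complex to $\Delta[J-a]$ by adding $\cA^a$ and then the rest of $\cB^a$. By \ref{ss:add}$(ii)$, it suffices to contract each link in the complex built so far. For a vertex $uD^A$ we use $u\Sigma$, where $\Sigma$ is formed from the two factors of the link.

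An element of $u\Sigma$ has type $A_1\cup A_2$, with $A_1\se A$, $A_2\se I-A$, and $\chi(A_1),\chi(A_2)\leq0$. It lies in $\Delta[J]$ unless $\chi(A_1)=\chi(A_2)=0$, so assume that both vanish.

Suppose $uD^A\in\cA^a$. We can choose $u$ with $u_{a,a+1}=0$, because $x_{a,a+1}(D)$ preserves $D^A$. If $A_1=A$, the element is in the link. Otherwise $A_1\cap J=\emptyset$, and $A_2\cap J$ is $\emptyset$ or $J-a$. So the element is in $\Delta[J]$ or in $\cB_0$.

Suppose $uD^A\in\cB^a$. If $A_2=\emptyset$, the element is in the link. Otherwise
\begin{equation}\label{e:types}
A_2\cap J=\{a\}\qquad\text{and}\qquad A_1\cap J\in\{\emptyset,J-a\}
\end{equation}
So the element is in $\cA^a$ or in $\Delta[J]$. In both cases Lemma~\ref{l:sigma} contracts the link.

\medskip\noindent\emph{Step 4: $\Delta[J]\cup\cA_1$ is $k$-acyclic.}
By Step~3, $(*)$ and \ref{ss:add}$(i)$, the complex $\Delta[J]\cup\cA_1\cup\cB_0$ is $k$-acyclic. We now regard it as obtained from $\Delta[J]\cup\cA_1$ by adding $\cB_0$, and we check the hypothesis of \ref{ss:add}$(ii)$.

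After translating by some $u$ with $u_{a,a+1}=0$, the vertex being added is $D^A$. By $(*)$ we may assume that $I-A$ is a union of one-element blocks. In particular, the block of $a+1$ lies in $A$.

Let $x=x_{a+1,a}(1)$, so that $xe_a=e_a+e_{a+1}$. It acts trivially on $D^A$ and on $D^I/D^A$, so it fixes the link. We will contract the link in $x\Sigma$. As $x\notin U$, we must check that the elements of $x\Sigma$ have types at all.

An element $W\in\Sigma$ of type $A_1\cup A_2$ has a basis $(w_i)$ as in Section~\ref{ss:flags}, with each $w_i$ supported on $A$ or on $I-A$. For $i\neq a$, the vector $xw_i-e_i$ is still supported on the blocks before that of $i$. So if $a\notin A_2$, then $xW$ has the same type as $W$. The same holds if $a\in A_2$ and $a+1\in A_1$, since we can replace $xw_a$ by $xw_a-w_{a+1}$. If $a\in A_2$ and $a+1\notin A_1$, then $xW$ has the type obtained by replacing $a$ with $a+1$, and it has slope $1$.

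In no case does $\chi$ of the type increase. So we need only consider $\chi(A_1)=\chi(A_2)=0$. If $A_2=\emptyset$, then $xW=W$ is in the link. Otherwise (\ref{e:types}) holds. If $A_1\cap J=J-a$, then $xW\in\Delta[J]$. If $A_1\cap J=\emptyset$, then $\chi$ of the new type is $\chi(a+1)-\chi(a)$, so $xW$ lies in $\Delta[J]$ or in $\cA_1$. This completes Step~4.

\medskip
If $\chi(a)>\chi(a+1)$, then $\cA_1$ is empty and $\Delta[J]$ is $k$-acyclic. Otherwise we add the rest of $\cA^{a+1}$ and then $\cB^{a+1}$. By $(*)$ and \ref{ss:add}$(i)$, the resulting complex $\Delta[J-(a+1)]$ is $k$-acyclic. This proves the claim.
\end{proof}

\section{Moving fillings into a cocompact subcomplex}\label{s:push}

The goal of this section is the following statement, which holds for every $D$.

\begin{proposition}\label{p:push}
For every $r$ there is an $r'$ with this property. If $z$ is a cellular chain in $Z$ of dimension at most $n-2$, and $\partial z$ lies in $Z(r)$, then $z$ differs by a boundary from a chain in $Z(r')$.
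\end{proposition}

Fix an upper bound $\delta\geq1$ for the diameters of the simplices of $E$.

\subsection{Descending along a linear function}
A vector $\chi\in\ZZ^n$ of sum zero is \emph{compatible} with $y\in E$ if $\chi_i>\chi_j$ implies $y_i>y_j$. The treatment of level simplices in the next proof follows Bux-Wortman \cite{BW2}.

\begin{lemma}\label{l:linear}
Let $\chi\in\ZZ^n$ be nonzero with sum zero. There is an integer-valued function $\nu$ on the cells of $Z$, and there are homomorphisms $h:C_j(Z)\to C_{j+1}(Z)$ for $j\leq n-2$, such that the following hold for every cell $c$ of dimension at most $n-2$ with position $y$.
\begin{quote}
$(i)$ $|\nu(c)-n\langle\chi,y\rangle|$ is bounded independently of $c$.

\medskip\noindent
$(ii)$ The cells of $h(c)$ have positions within $2\delta$ of $y$.

\medskip\noindent
$(iii)$ If $\chi$ is compatible with all points within $\delta$ of $y$, then $(1-\partial h-h\partial)c$ is a combination of cells $c'$ with $\nu(c')<\nu(c)$.
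\end{quote}
\end{lemma}

\begin{proof}
The \emph{height} of a vertex of $Z_\pi$ over $v\in E$ is the integer $\langle\chi,v\rangle$. The height of a simplex $\tau$ is the greatest height of its vertices, and the \emph{top} of $\tau$ is the face spanned by the vertices of that height. Every class $C$ of the top has $\chi(C)=0$. Call $C$ \emph{null} if $\chi$ vanishes identically on it. At least one class is not null.

The \emph{core} of $\tau$ is obtained from its top by deleting every vertex that lies between two null classes. The \emph{depth} of $\tau$ is the number of non-null classes of its top, plus the total cardinality of the null classes. It lies between $1$ and $n$. A face of $\tau$ has smaller height, or has the same height and smaller depth, or has the same core. Define
$$\nu(\tau\times\pi)=n\cdot\text{height}(\tau)+\text{depth}(\tau)+\dim\pi$$
Then $(i)$ holds. Write $\partial=\partial_0+\partial_1$, where $\partial_0$ collects the faces with the same $\pi$ and the same core. The map $\partial_0$ preserves $\nu$, and $\partial_1$ lowers it.

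Fix $\pi$, with $b$ blocks, and a core $\sigma$ with classes $C_0,\ldots,C_e$. By Lemma~\ref{l:link}, the simplices with core $\sigma$ are the joins of $\sigma$ with the possibly empty simplices of $L=L_0*\cdots*L_e$. Here $L_j=\Delta_{C_j}$ if $C_j$ is null. Otherwise $L_j$ is the part of $\Delta_{C_j}$ where $\chi(A)<0$. With the differential $\partial_0$, the corresponding cells of $Z$ form the reduced chain complex of $L$, shifted up by $e+1+n-b$.

Suppose $\chi$ is compatible with the points under $\sigma$. Then on each $C_j$ it is nonincreasing and constant on blocks. If $C_j$ has $b_j$ blocks, then $L_j$ is $(b_j-3)$-acyclic, by Theorem~\ref{t:hemi} or by Lemma~\ref{l:closed} with $\psi=0$. So the shifted complex has no homology below degree
$$\sum_j(b_j-2)+e+(e+1+n-b)=\Big(\sum_jb_j-b\Big)+n-1\geq n-1$$
It is a complex of free abelian groups, so we can choose $h$ on it with $\partial_0h+h\partial_0=1$ in degrees at most $n-2$. On the cells with other cores put $h=0$.

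Now $h$ preserves cores and $\nu$, which gives $(ii)$. In the situation of $(iii)$ we have $(1-\partial h-h\partial)c=-(\partial_1h+h\partial_1)c$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:push}}
We patch together finitely many of these homotopies, in the spirit of Bieri-Renz \cite{BR}.

Let $\epsilon=1/(6n\delta)$. For each unit vector $u\in E$, Dirichlet's approximation theorem gives $\lambda>0$ and a nonzero $\chi\in\ZZ^n$ of sum zero with $|\lambda u-\chi|<\epsilon$. So the unit sphere is covered by finitely many open sets
$$O_i=\{\,u\mid|\lambda_iu-\chi^i|<\epsilon\,\}\qquad 1\leq i\leq s$$
Let $h_i$ be the map that Lemma~\ref{l:linear} gives for $\chi^i$. For an integer $N$ to be chosen below, put
$$\Psi_i=1-\partial h_i-h_i\partial\qquad\text{and}\qquad H_i=h_i(1+\Psi_i+\cdots+\Psi_i^{N-1})$$
Then $\partial H_i+H_i\partial=1-\Psi_i^N$ in degrees at most $n-2$.

Let $\rho$ be the greatest norm of the position of a cell of $z$. We show that if $\rho$ is large in terms of $r$ and $N$, then adding a boundary to $z$ lowers $\rho$ by at least $1$. This proves the proposition.

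Let $\Omega_i$ be the set of $y\in E$ with $|y|>\rho/2$ and $y/|y|\in O_i$. Unequal coordinates of $\chi^i$ differ by at least $1$, and $\epsilon<1/2$. So for large $\rho$, the vector $\chi^i$ is compatible with all points within $(3N+2)\delta$ of $\Omega_i$.

Let $c$ be a cell of dimension at most $n-2$ with position $y\in\Omega_i$, or a face of such a cell. Let $y'$ be the position of a cell of $\Psi_i^kc$, where $k\leq N$. By Lemma~\ref{l:linear},
$$|y'-y|\leq(3k+1)\delta\qquad\text{and}\qquad\langle\chi^i,y'-y\rangle\leq-k/n+O(1)$$
Hence $\lambda_i\langle y/|y|,y'-y\rangle\leq-k/(2n)+O(1)$. Also
$$|y'|\leq|y|+\langle y/|y|,y'-y\rangle+|y'-y|^2/(2|y|)$$
So there are $\kappa,\beta>0$, independent of $N$, such that for large $\rho$
\begin{equation}\label{e:gain}
|y'|\leq|y|-\kappa k+\beta
\end{equation}
Put $\beta'=\beta+4\delta$, and choose $N$ with $\kappa N\geq s\beta'+1$.

Let $P_i$ be the projection onto the cells with positions in $\Omega_i$. Put $z_0=z$ and
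\begin{align*}
z_i&=z_{i-1}-\partial H_iP_iz_{i-1}\\
&=(1-P_i)z_{i-1}+\Psi_i^NP_iz_{i-1}+H_i\partial P_iz_{i-1}
\end{align*}
The chain $\partial z_{i-1}=\partial z$ is far from $\Omega_i$. So each cell of $\partial P_iz_{i-1}$ is a face both of a cell of $P_iz_{i-1}$ and of a cell of $(1-P_i)z_{i-1}$.

Assign to each cell of $z_i$ a \emph{parent}, a cell of $z_{i-1}$ from which it arises. For the third term we take the parent in $(1-P_i)z_{i-1}$. A cell lies within $(3N+3)\delta$ of its parent. By (\ref{e:gain}), the norm of its position exceeds that of its parent by at most $\beta'$, and by at most $\beta'-\kappa N$ if the parent lies in $\Omega_i$.

Suppose a cell of $z_s$ has position $y$ with $|y|>\rho-1$. All its ancestors lie within $s(3N+3)\delta$ of $y$. By the Lebesgue number lemma, for large $\rho$ they all lie in a single $\Omega_i$. Then $|y|\leq\rho+s\beta'-\kappa N\leq\rho-1$, a contradiction. So $z_s$ is the required chain. \qed

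\section{Proof of the main result (Theorem~\ref{t:main})}\label{s:proof}

Now $D=\OS$, $R=\OS[t]$, and $m=n-2$. The positive half is vacuous for $n=2$, so until Section~\ref{ss:neg} we assume $n\geq3$.

\subsection{Solvable stabilizers}
Let $T$ be the diagonal subgroup of $\SL_n(\OS)$. It is a finitely generated abelian group, and it normalizes each $\Gamma_{\sigma,\pi}$. So $\Lambda=\Gamma\times T$ acts on $Z$ by $(\gamma,d)(g,p)=(\gamma gd^{-1},p)$. The cell stabilizers are isomorphic to the groups $\Gamma_{\sigma,\pi}\rtimes T$.

\begin{lemma}\label{l:solv}
$\Gamma_{\sigma,\pi}\rtimes T$ is of type $FP_\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the ring of integers of $K$. The elements of $\Gamma_{\sigma,\pi}$ with coefficients in $\mathcal O$ form a finitely generated nilpotent group $\Gamma^0$. If $\OS=\mathcal O$, we are done.

Otherwise write $\OS=\mathcal O[1/\varpi]$. Let $d\in T$ have entries $\varpi^{k_i}$, where the $k_i$ decrease strictly along an order that makes $\Gamma_{\sigma,\pi}$ upper triangular. Then $d\Gamma^0d^{-1}\se\Gamma^0$ and $\bigcup_kd^{-k}\Gamma^0d^k=\Gamma_{\sigma,\pi}$. So $\Gamma_{\sigma,\pi}\rtimes\langle d\rangle$ is an ascending HNN extension of $\Gamma^0$, and it is of type $FP_\infty$. It is normal, with finitely generated abelian quotient.
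\end{proof}

\subsection{Type $FP_{n-2}$}
We adapt the proof of Brown's criterion \cite{Br} to allow for the homology of $Z$. Let $M$ denote an arbitrary direct product of copies of $\ZZ\Lambda$. By Bieri-Eckmann \cite{BE}, a module $B$ is of type $FP_k$, for $k\geq1$, if and only if for all such $M$ the map $M\otimes_\Lambda B\to\prod B$ is an isomorphism and ${\rm Tor}^\Lambda_p(M,B)=0$ for $0<p<k$.

By Lemma~\ref{l:solv}, $C_*(Z(r))$ is a bounded complex of modules of type $FP_\infty$. Hence the equivariant homology of $Z$ is
$$H_j^\Lambda(Z;M)=\varinjlim_r\prod H_j(Z(r))$$
Let $j<m$. Proposition~\ref{p:push} shows that $H_j(Z(r'))\to H_j(Z)$ is onto, and that the kernel of $H_j(Z(r))\to H_j(Z)$ dies in $H_j(Z(r'))$. Therefore
\begin{equation}\label{e:prod}
H_j^\Lambda(Z;M)=\prod H_j(Z)\qquad\text{for }j<m
\end{equation}
For $j=0$ this says that $\Lambda$ is of type $FP_1$.

Suppose $\Lambda$ is of type $FP_k$, with $1\leq k<m$. For $q\leq k$, the module $H_q(Z)$ is finitely generated over $\ZZ$ by Corollary~\ref{c:fg}, and so it is of type $FP_k$. Consider the spectral sequence
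$$E^2_{pq}={\rm Tor}^\Lambda_p(M,H_q(Z))\ \Longrightarrow\ H^\Lambda_{p+q}(Z;M)$$
For $q\leq k$ we have $E^2_{pq}=0$ when $0<p<k$, and by (\ref{e:prod}) the edge map $E^2_{0q}\to H^\Lambda_q(Z;M)$ is an isomorphism. So no nonzero differential leaves $E^2_{k0}$, while $E^\infty_{k0}=0$. Thus ${\rm Tor}^\Lambda_k(M,\ZZ)=0$, and $\Lambda$ is of type $FP_{k+1}$.

By induction $\Lambda$ is of type $FP_m$, and so is its retract $\Gamma$.

\subsection{Finite presentation}
Let $n\geq4$. The group $K_2(n,R)=\pi_1(V_n)$ is central in ${\rm St}_n(R)$ \cite{vdK1}. So by Proposition~\ref{p:stab},
$$K_2(n,R)=H_1(V_n)=H_1(V_\infty)=K_2(\OS)$$
which is finitely generated. Krsti\'c-McCool proved that ${\rm St}_n(R)$ is finitely presented whenever $n\geq4$ and $R$ is a finitely presented ring \cite{KM}. Hence $\Gamma$ is finitely presented, and it is of type $F_{n-2}$.

Corollary~\ref{c:four} follows as well, because $K_2(\ZZ)$ is generated by the element displayed there \cite{Mi}.

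\subsection{Failure of $FP_{n-1}$}\label{ss:neg}
For $\OS=\ZZ$ this is Theorem~\ref{t:bmw}. For general $\OS$ we use a variant of Gandini's argument \cite{G}.

The group $\Gamma$ acts on the building of $\SL_n(K((t^{-1})))$, which is contractible and has dimension $n-1$. The entries of a cell stabilizer have bounded degree. So the stabilizer embeds in some $\SL_n(\OS[t]/t^k)\leq{\bf GL}_{nk}(\OS)$, and it has finite rational cohomological dimension \cite{BS}.

Suppose $\QQ$ has a projective $\QQ\Gamma$-resolution that is finitely generated through degree $n-1$. An augmentation-preserving chain map from it to the rational chains of the building lands in a subcomplex $C'$ with finitely many orbits of cells. Then $H^j(\Gamma;B)$ is a retract of ${\rm Ext}^j_{\QQ\Gamma}(C',B)$ for every $\QQ\Gamma$-module $B$. The latter vanishes for large $j$, uniformly in $B$. This is impossible, since $\Gamma$ contains free abelian groups of every rank. \qed

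\section{Appendix: Stability and a proof of Proposition~\ref{p:stab}}\label{s:app}

Throughout, $R=\OS[t]$. The ring $\ZZ[t]$ has stable rank $3$ \cite{GMV}, so Suslin's stability theorem \cite{Su2} falls one degree short of Proposition~\ref{p:stab}. We follow Suslin's strategy, which derives stability from van der Kallen's theorem on unimodular sequences \cite{vdK2}. The extra degree comes from the congruence subgroup property of $\SL_2$. Church-Farb-Putman \cite{CFP} use that property for a similar purpose over Dedekind domains.

We use two standard facts; see \cite{Lam}. Finitely generated stably free $R$-modules are free. Elementary matrices act transitively on unimodular rows of length at least $3$ over a noetherian ring of dimension at most $1$. By the second fact, for $N\geq3$ every surjection $R^N\to R/\fa$ lifts to a surjection $R^N\to R$.

\subsection{Good elements}
Call $c\in R$ \emph{good} if, for every ideal $\fa$ containing $c$, elementary matrices act transitively on the unimodular rows of length $2$ over $R/\fa$. Units are good. An ideal is \emph{good} if it contains a good element.

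\begin{lemma}\label{l:good}
If $uR+vR=R$, then $u+vR$ contains a good element.
\end{lemma}

\begin{proof}
We may assume $v\neq0$. Choose a maximal ideal $\mathfrak p$ of $\OS$ that does not contain the leading coefficient of $v$. By Dirichlet's theorem for polynomials \cite{Ro}, there is a polynomial $\bar w$ over $\OS/\mathfrak p$, of degree $k\geq2$ with $k-1>\deg u$, such that $\bar u+\bar v\bar w$ is irreducible. By the Chinese remainder theorem, $\bar w$ has a lift $w$ of degree $k$ whose leading coefficient is a nonunit and is comaximal with its next coefficient. Put $c=u+vw$.

Reduction modulo $\mathfrak p$ shows that $c$ is irreducible over $K$. Also $c$ is nonzero modulo every maximal ideal of $\OS$. Indeed, if $v$ vanishes there then $u$ does not, and otherwise $vw$ has larger degree than $u$. Hence $R/cR=\OS[\theta]$ for a root $\theta$ of $c$. The leading coefficient of $c$ is a nonunit, so $\theta$ is not integral over $\OS$.

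The integral closure $B$ of $\OS[\theta]$ is therefore a ring of $S'$-integers in a number field, where $S'$ contains a finite place. Moreover $\OS[\theta]$ contains a nonzero ideal $\mathfrak f$ of $B$. The subgroup generated by $x_{12}(\mathfrak f)$ and $x_{21}(\mathfrak f)$ has finite index in $\SL_2(B)$ \cite{Va,Li}, and every finite index subgroup of $\SL_2(B)$ contains a principal congruence subgroup \cite{Se}.

The proper quotients of $\OS[\theta]$ are finite, and over a finite ring $\SL_2$ is generated by elementary matrices. By the previous paragraph, the same is then true over $\OS[\theta]$. So $c$ is good.
\end{proof}

For a good ideal $\fb$, let $\cC_\fb$ consist of $0$ and the good elements of $1+\fb$.

\begin{lemma}\label{l:two}
Let $\fb$ be good, and let $\lambda:R^2\to R/\fa$ be onto. Then $\lambda$ takes some unimodular vector into the image of $\cC_\fb$.
\end{lemma}

\begin{proof}
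After a change of basis, $\lambda\equiv(1,0)$ modulo $\fa+\fb$. So $\lambda$ has a lift $(u,u')$ with $u\in1+\fb$ and $u'\in\fb$. No maximal ideal contains $u$, $u'$ and $\fa\fb$. By Lemma~\ref{l:good} there is a good element in $u+ru'+\fa\fb$ for some $r\in R$. It lies in $1+\fb$, and its image is $\lambda(1,r)$.
\end{proof}

\subsection{Partial bases}
Let $\cF_N$ be the following simplicial complex. Its vertices are the pairs $(i,v)$, where $i\in[N]$ is the \emph{color} and $v\in R^N$ is unimodular. Vertices span a simplex if their colors are distinct and their vectors are distinct members of a basis.

Given a surjection $\lambda:R^N\to R/\fa$ and a set $\cC\se R/\fa$, let $\cF(\lambda,\cC)$ be the full subcomplex where $\lambda(v)\in\cC$. Call $(\lambda,\cC)$ \emph{allowed} if $\cC$ contains the image of some $\cC_\fb$, or if $\fa=0$ and $\cC=\{0,1\}$.

\begin{lemma}\label{l:frames}
If $(\lambda,\cC)$ is allowed, then $\cF(\lambda,\cC)$ is $(N-3)$-connected. In particular, $\cF_N$ is $(N-3)$-connected.
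\end{lemma}

\begin{proof}
We induct on $N$. There is nothing to prove for $N\leq1$. For $N=2$ the complex is nonempty, by Lemma~\ref{l:two} or because $\lambda$ takes the value $1\in R$. Let $N\geq3$. After lifting $\lambda$ and pulling back $\cC$, we may assume that $\fa=0$.

Let $f$ be a $p$-simplex of $\cF_N$, and let $\fa_f$ be the ideal generated by the values of $\lambda$ on $f$. Then $\lambda$ induces a surjection $\bar\lambda:R^N/\langle f\rangle\to R/\fa_f$. For $\cC'\se R$ with image $\bar\cC'$, the complex ${\rm Lk}(f)\cap\cF(\lambda,\cC')$ is a \emph{complete join} over $\cF(\bar\lambda,\bar\cC')$. That is, each vertex is replaced by a nonempty set of lifts, and each simplex by the join of these sets.

Hatcher-Wahl \cite[Proposition 3.5]{HW} show that a complete join over a complex $L$ is $k$-connected if $L$ is $k$-connected and the link of each $j$-simplex of $L$ is $(k-j-1)$-connected. The links in an allowed complex are themselves complete joins over allowed complexes. So induction gives:
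\begin{quote}
$(**)$ If $(\bar\lambda,\bar\cC')$ is allowed, then any complete join over $\cF(\bar\lambda,\bar\cC')$ is $(N-p-4)$-connected.
\end{quote}

Now let $L\se L'$ be full subcomplexes of $\cF_N$. Suppose that $L$ is $(N-3)$-connected, and that ${\rm Lk}(f)\cap L$ is $(N-p-4)$-connected for each $p$-simplex $f$ of $L'$ disjoint from $L$. Attaching the joins $f*({\rm Lk}(f)\cap L)$ in order of dimension shows that $L'$ is $(N-3)$-connected. We apply this along the chain
$$L_1\se L_2\se\cF(\lambda,\{0,1\})\se\cF(\lambda,\cC_\fb)\se\cF(\lambda,\cC)$$
whose last two terms are omitted if $\cC=\{0,1\}$.

The complex $L_1$ consists of the vertices of color $N$ with $\lambda=1$ and the vertices of the other colors with $\lambda=0$. It is the join of $\cF_{N-1}$ with a nonempty set, so it is $(N-3)$-connected.

To get $L_2$, add the remaining vertices with $\lambda=1$. Here $\fa_f=R$, and ${\rm Lk}(f)\cap L_1$ is a complete join over $\cF_{N-p-1}$.

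To get $\cF(\lambda,\{0,1\})$, add the vertices of color $N$ with $\lambda=0$. Here $f$ is a vertex, $\fa_f=0$, and $\bar\cC'=\{0,1\}$.

To get $\cF(\lambda,\cC_\fb)$, we add vertices with good values. Here $\fa_f$ is good, and $\bar\cC'=\{0,1\}$ is the image of $\cC_{\fa_f}$.

In the last step, $\bar\cC'$ is the image of $\cC_\fb$. So $(**)$ applies at every step.
\end{proof}

\subsection{Exchanging two indices}
For nonempty $J\se[N]$, let $Y_J=\bigcup_{i\in J}V_{[N]-i}\se V_N$.

\begin{lemma}\label{l:exchange}
If $l\in J$, then $H_*(V_N,V_{[N]-l})\to H_*(V_N,Y_J)$ is injective.
\end{lemma}

\begin{proof}
We enlarge $J$ one element at a time. So it suffices to show, for $j\notin J$, that $H_*(Y_{J\cup j},Y_J)\to H_*(V_N,Y_J)$ is zero. The source is the homology of $V_{[N]-j}$ relative to $\bigcup_{i\in J}V_{[N]-j-i}$.

Let $w=x_{jl}(1)x_{lj}(-1)x_{jl}(1)$, and let $\gamma$ be the path of three edges from $1$ to $w$ through the partial products. Conjugation $g\mapsto g^w=w^{-1}gw$ maps $V_{[N]-j}$ to $V_{[N]-l}$. We claim that
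$$(g,h)\mapsto gh\qquad\text{and}\qquad(g,h)\mapsto hg^w$$
are simplicial maps $V_{[N]-j}\times\gamma\to V_N$.

For the first map, take a linear order on $[N]-j$, and insert $j$ next to $l$ to form a block. The block unitriangular group is normalized by the vertices of $\gamma$. We then order $j$ and $l$ according to the edge of $\gamma$. For the second map, conjugating $x_{lj}(r)$ or $x_{jl}(r)$ by an element of $\SL_{[N]-l}(R)$ gives a matrix whose off-diagonal entries lie in row $l$ or in column $l$. We place $l$ first or last accordingly.

The two maps are homotopies to $g\mapsto gw$, from the inclusion and from $g\mapsto g^w$ respectively. They agree on $V_{[N]-j-l}$. For $i\neq j,l$, both carry $V_{[N]-j-i}$ into $V_{[N]-i}$. So the difference of the associated chain homotopies is defined on relative chains. It is a homotopy from the inclusion to $g\mapsto g^w$, which is zero modulo $Y_J$.
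\end{proof}

\subsection{Proof of Proposition~\ref{p:stab}}
We induct on $N$. The statement is empty for $N\leq2$, and for $N=3$ it holds because $V_3$ is connected. Let $N\geq4$ and $q\leq N-3$, and assume that $H_j(V_N,V_{N-1})=0$ for $j<q$.

Let $\cF\se\cF_N$ be the union of the $\SL_N(R)$-translates of the simplex $\{(i,e_i)\}_{i\in[N]}$. It contains the $(N-2)$-skeleton of $\cF_N$. By Lemma~\ref{l:frames} it is $(N-3)$-connected, and in particular simply connected.

For a simplex $f$ of $\cF$, let $V(f)\se V_N$ consist of the simplices all of whose vertices $g$ satisfy $ge_i=v$ for every $(i,v)\in f$. Each unitriangular group fixes some $e_i$, so these subcomplexes cover $V_N$.

If $f=\{(i,e_i)\}_{i\in J}$, then a tuple of vertices of $V(f)$ is a simplex exactly when its projection to $\SL_{[N]-J}(R)$ is a simplex. So the inclusion $V_{[N]-J}\se V(f)$ is a homotopy equivalence. Every $f$ is a translate of one of these. Our two induction hypotheses now give, for a $p$-simplex $f$,
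\begin{equation}\label{e:low}
H_j(V_N,V(f))=0\quad\text{if }j+p<q,\text{ or if }j+p=q\text{ and }p\geq1
\end{equation}

For a subcomplex $L\se\cF$, let $\Theta(L)$ be the total complex of the double complex $\bigoplus_{f\in L}C_*(V_N,V(f))$. By Mayer-Vietoris, $\Theta(\cF)$ has the homology of $\widetilde C_*(\cF)\otimes C_*(V_N)$. Hence $H_q(\Theta(\cF))=0$.

Similarly, for a closed simplex $\bar f$ with set of colors $J$, the homology of $\Theta(\bar f)$ is a translate of $H_*(V_N,Y_J)$. Let $l\in J$. The pair $(Y_J,V_{[N]-l})$ has no homology in degrees at most $N-4$. Indeed, in the Mayer-Vietoris spectral sequence for the pairs $(V_{[N]-i},V_{[N]-i-l})$ with $i\in J-l$, the $(p+1)$-fold intersections are copies of $(V_{N-p-1},V_{N-p-2})$. Together with Lemma~\ref{l:exchange}, this shows that
$$H_q(\Theta(v))\to H_q(\Theta(\bar f))$$
is an isomorphism for every vertex $v$ of $f$.

Thus $f\mapsto H_q(\Theta(\bar f))$ is a local system on $\cF$. Since $\cF$ is simply connected, it is constant, with value $H_q(V_N,V_{N-1})$. This gives a surjection
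$$\phi:\bigoplus_vH_q(\Theta(v))\to H_q(V_N,V_{N-1})$$

Finally, build $\cF$ one skeleton at a time. By (\ref{e:low}), attaching a simplex $f$ of positive dimension creates no new classes in $H_q(\Theta)$. The classes that it kills come from the kernel of $\bigoplus_{v\in f}H_q(\Theta(v))\to H_q(\Theta(\bar f))$, and $\phi$ vanishes on that kernel. So $\phi$ factors through $H_q(\Theta(\cF))=0$. Therefore $H_q(V_N,V_{N-1})=0$. \qed

\end{document}
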